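\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CA}{\mathcal A}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\tS}{\tilde S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{defX}{Definition}
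\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Deformations of Gorenstein threefold singularities]
{The versal base of a Gorenstein threefold singularity is cut out by a moment map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an isolated Gorenstein singularity of dimension three with link
$L$. After adding finitely many parameters for a volume form, we embed its
versal base space into a family of symplectic manifolds over $H^3(L,\C)$.
The equations are the components of a moment map, and their ideal is closed
under the Poisson bracket.
\\
Every irreducible component is coisotropic. If $X$ is quasihomogeneous, then
every component has dimension at least $\frac12(\dim T^1-b_3(L))$. If $X$ is
canonical, then the periods map every component dominantly to a rational linear
subspace. This extends the linearity of the components in the toric case.
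\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $X$ be an isolated singularity over $\C$ and $S$ the base space of its
semiuniversal deformation. Obstruction theory tells us that $S$ is cut out in
$T^1$ by at most $\dim T^2$ equations. Since $T^2$ is often larger than
$T^1$, this need not even bound the dimension of a component from below.

Much more is known for toric singularities. Altmann \cite{Al} computed $S$ for
the isolated toric Gorenstein singularities of dimension three. Here $T^1$
lives in a single degree, opposite to that of the volume form. The equations
are weighted power sums, two in each degree, and the components are linear
subspaces indexed by Minkowski decompositions of a polygon. Altmann and Kastner
\cite{AK} extended the construction to one degree of a toric variety that is
smooth in codimension two. The hypotheses on the cone and on the degree were
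weakened in \cite{ACF} and removed in \cite{Fi}. All these results rest on the
torus action.

\subsection{}
We ask which structure the base space has when there is no torus, and we treat
{\em all} isolated Gorenstein singularities $(X,0)$ of dimension three. This
is a large class. It contains, for instance, the canonical cone over every
smooth regular surface with ample canonical class.

The role of the polygon is taken over by the link $L$, a closed oriented
5-manifold, and by a volume form $\Omega$, i.e.\ a nowhere vanishing
holomorphic 3-form on $U:=X\setminus\{0\}$. Four numbers will occur.

\begin{defX}
We put $\tau:=\dim T^1$, $\;b:=\dim H^3(L,\C)$, and
\[
s:=\dim H^0(U,\Omega^3)/dH^0(U,\Omega^2),\qquad
\rho:=\rank\big[d:H^1(U,\Omega^1)\to H^1(U,\Omega^2)\big].
\]
\end{defX}

The pair $(X,\Omega)$ has a semiuniversal deformation over
$\tS:=S\times\C^s$. Restricting the volume forms of its fibers to the link gives
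a family of closed 3-forms on $L$. Their classes define the {\em period map}
$p:\tS\to H:=H^3(L,\C)$. Let $W\subseteq T_0\tS$ be the kernel of its
differential.

\begin{thA}
There is a closed embedding of $\tS$ into the germ $V$ of $W\times H$ at
$(0,[\Omega])$, with second component $p$, and the family of closed 3-forms
extends to a family $\varphi$ over $V$, such that the following holds.
\\[0.5ex]
{\rm(1)} The formula $\sigma(v,u):=\int_L d^{-1}v(\varphi)\wedge u(\varphi)$
defines symplectic forms on the fibers of $V\to H$, hence a Poisson bracket on
$V$.
\\[0.5ex]
{\rm(2)} The ideal $I$ of $\tS$ satisfies $\{I,I\}\subseteq I$. The
Hamiltonian vector fields of its elements generate exactly the formal vector
fields on $\tS$ along which the deformation of $(X,\Omega)$ is trivial.
\\[0.5ex]
{\rm(3)} $I$ is generated by the functions
\[
\mu_\xi:=\frac12\int_L\iota_\xi\varphi\wedge\varphi ,
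\]
where $\xi$ runs through the volume preserving vector fields on $X$, cf.\
(\ref{mu}).
\end{thA}

Thus the deformations of $(X,\Omega)$ form a Hamiltonian reduction, and the
obstructions are tied to the automorphisms. For example, if $b=0$, then $X$ is
unobstructed if and only if every volume preserving vector field extends to
all infinitesimal deformations of $(X,\Omega)$, cf.\ (\ref{product}).

\subsection{}
The property $\{I,I\}\subseteq I$ is not automatically inherited by the
radical; the square of a maximal ideal has it, too. Hence the following
statement about the reduced base space needs an additional argument.

\begin{thB}
Every irreducible component of $\tS$ is coisotropic in $V$. Every irreducible
component $Z_0$ of $S$ satisfies
\[
\dim Z_0\;\ge\;\rho/2\;\ge\;(\tau-s-b)/2 .
\]
If $X$ is quasihomogeneous, then $\dim Z_0\ge(\tau-b)/2$.
\end{thB}

No assumption on $T^2$ is made, and the component need be neither a smoothing
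component nor generically reduced. In particular, a quasihomogeneous $X$ with
$b=0$ never has a non-reduced point as its base space. The non-reduced point
in the example of \cite[Sect.~7]{AK} is the base space of a Gorenstein cone with
$\tau=b=1$, so the term $b$ cannot be omitted.

\begin{thC}
Assume that $X$ is canonical. For every irreducible component $Z$ of $\tS$
there is a rational linear subspace $H_Z\subseteq H$ such that $p$ maps $Z$ to
$H_Z$ and is generically a submersion. It is the image of $H^3(X_t,\C)$ for a
generic fiber $X_t$ over $Z$.
If $W=0$, then $p$ embeds $S$ into $H$, and $S_{\rm red}$ is a union of
rational linear subspaces.
\end{thC}

For quasihomogeneous canonical $X$, the condition $W=0$ says that $T^1$ is
concentrated in the degree opposite to that of $\Omega$. So the toric
singularities belong to the extreme case in which the Poisson bracket
vanishes.

These theorems describe the structure of the base space. They do not enumerate
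its components, and they do not apply to non-Gorenstein singularities.

\subsection{}
Several ingredients come from earlier work. The symplectic form on the exact
3-forms of a 5-manifold, and the moment map for its diffeomorphisms, were
studied by Donaldson and Lehmann \cite[Sect.~4]{DL}. The description of complex
threefolds with a volume form by closed 3-forms is Hitchin's \cite{Hi}. For
hypersurfaces, which are unobstructed, Varchenko and Givental \cite{VG} obtained
Poisson structures on the base space from the intersection form.

The relation of $H^1(U,\Omega^1)$ and $H^1(U,\Omega^2)$ to Hodge theory is
central in \cite{NS,FL}. Unobstructed subspaces of $T^1$ were constructed from
CR geometry in \cite{AM} and from crepant resolutions in \cite{Gro}.
Section~\ref{unobs} adapts the $T^1$-lifting arguments of Namikawa \cite{Na} and
Gross \cite{Gro}. What is new here is the description of the entire, possibly
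obstructed, base space.

\subsection{}
In Sect.~\ref{tangent} we prove a duality statement with coefficients in Artin
rings. Sect.~\ref{KS} constructs the family over $\tS$ and expresses its
Kodaira-Spencer map by forms on the link. Theorem~A is proved in
Sects.~\ref{bracket} and~\ref{obst}. Sect.~\ref{unobs} produces unobstructed
directions from a minimal model, and Sect.~\ref{comp} applies this to the general
fiber over a component. The last section treats the quasihomogeneous case and
two examples.

\section{The tangent space}\label{tangent}

\subsection{}\label{setup}
We represent the germ by a closed subspace $X$ of a small ball in $\C^e$, and
$L$ is its intersection with a smaller concentric sphere. Then $X$ is Stein,
and $U$ is diffeomorphic to $L\times\R$. Since $X$ has depth three,
\[
H^1(U,\CO)=H^1(U,\Omega^3)=0,
\]
and restriction is an equivalence between the infinitesimal deformations of
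$X$ and those of $U$, cf.\ \cite{Sch}. The map $\xi\mapsto\iota_\xi\Omega$
identifies vector fields with 2-forms, and volume preserving vector fields with
closed 2-forms. In particular, $T^1=H^1(U,\Omega^2)$.

\subsection{}\label{groups}
Let $A$ be a local Artin $\C$-algebra with residue field $\C$. A deformation of
$(X,\Omega)$ over $A$ is a deformation $X_A$ of $X$ together with a relative
3-form on $U_A$ lifting $\Omega$. For a finite $A$-module $M$ we write
$\Omega^p_M:=\Omega^p_{U_A/A}\otimes_AM$ and $M^\vee:=\Hom_\C(M,\C)$.

\begin{defX}
$\;T(M):=\HH^3(U,\Omega^{\ge2}_M)\;$ and $\;T'(M):=\HH^2(U,\Omega_M^{\le1})$.
\end{defX}

By the Poincar\'e lemma, $T(M)$ is the first cohomology of the sheaf of closed
2-forms. Locally, every volume form equals $dz_1\wedge dz_2\wedge dz_3$ in
suitable coordinates, which we call {\em unimodular}. Hence $T(M)$ classifies
the extensions of our deformation to the ring $A\oplus M$ with $M^2=0$.
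With $B(M):=H^0(U,\Omega^3_M)/dH^0(U,\Omega^2_M)$ there are exact sequences
\begin{gather}
H^2(L,M)\to T'(M)\stackrel{\partial}{\to}T(M)\to H\otimes M\to
\HH^3(U,\Omega_M^{\le1}),\label{seq1}\\
0\to B(M)\to T(M)\to H^1(U,\Omega^2_M)\to0,\label{seq2}\\
0\to H^1(U,\Omega^1_M)\to T'(M)\to H^2(U,\Omega^0_M)\stackrel{d}{\to}
H^2(U,\Omega^1_M).\label{seq3}
\end{gather}

For $q\ge1$ the groups $H^q(U,\Omega^p_M)$ are local cohomology groups at $0$.
So they do not depend on the radius of the ball, and by the sequences above
neither do $T'(M)$, $T(M)$ and $B(M)$. The stalk of the holomorphic de Rham
complex at an isolated singularity has finite-dimensional cohomology
\cite{BH}. Thus $s=\dim B(\C)$ is finite, and $\dim T(\C)=\tau+s$. By induction
on the length, all $T(M)$ are finite-dimensional.

\subsection{}\label{smooth}
Let $\CA^\bullet$ be the sheaf of complex $C^\infty$-forms on $U$. A {\em smooth
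trivialization} of $U_A$ is an $A$-algebra homomorphism
$\CO_{U_A}\to\CA^0\otimes A$ lifting the inclusion $\CO_U\subseteq\CA^0$. We fix
one; those that we need are constructed in (\ref{forms}).

Let $F^p\subseteq\CA^\bullet\otimes A$ be the ideal generated by
$\Omega^p_{U_A/A}$, and put $F^p_M:=F^p\otimes_AM$. The differentials of local
coordinates of $U_A$, together with the $d\bar z_i$ of the special fiber, form
a frame of $\CA^1\otimes A$. Hence the quotients $F^p/F^{p+1}$ are $A$-flat. The
Dolbeault lemma and induction on the length show that $F^p_M$ is a fine
resolution of $\Omega_M^{\ge p}$. We will often use that
\[
F^2\wedge F^2\subseteq F^4=0 .
\]

A class in $T(M)$ is given by a closed 3-form $\psi$ in $F^2_M$. A class in
$T'(M)$ is given by a 2-form $\beta$ with $d\beta\in F^2_M$, and
$\partial[\beta]=[d\beta]$. By Stokes' theorem and $F^4=0$, there is a well
defined pairing
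\[
T'(M)\times T(M^\vee)\to\C,\qquad
\langle[\beta],[\psi]\rangle:=\int_L\beta\wedge\psi .
\]

\begin{lemma}\label{duality}
{\rm(1)} This pairing is perfect.
\\[0.5ex]
{\rm(2)} Let $A=\C$ and $e\in\HH^3(U,\Omega^{\le1})$. If
$\int_L\iota_\xi\Omega\wedge e=0$ for all volume preserving vector fields $\xi$
on $X$, then $e=0$.
\end{lemma}

\begin{proof}
Let $\Gamma^p(M)$ be the space of germs at $0$ of sections of $\Omega^p_M$ on
punctured neighborhoods. It is the stalk of a coherent sheaf on $X_A$ and carries
the usual (DFS) topology. The dualizing sheaf of $U_A$ is $\Omega^3_{A^\vee}$,
and $X_A$ is Cohen-Macaulay. So local duality on $X_A$, cf.\ \cite{BS}, says that
the wedge product followed by the trace identifies
\begin{itemize}
\item $H^1(U,\Omega^p_M)$ with the dual of $H^1(U,\Omega^{3-p}_{M^\vee})$, and
\item $H^2(U,\Omega^p_M)$ with the topological dual of $\Gamma^{3-p}(M^\vee)$.
\end{itemize}
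We may replace the trace by $\int_L$. For $A=\C$ they agree up to a non-zero
constant. In general, $\int_L$ is a continuous functional on the dual
$H^2(U,\Omega^3_{A^\vee})$ of $\CO_{X_A,0}$. So it differs from the trace by
multiplication with a germ, and this germ is a unit by the case $A=\C$.

By Stokes' theorem, the operators $d$ are adjoint to each other up to sign.
The image of $d:\Gamma^2(M^\vee)\to\Gamma^3(M^\vee)$ has finite codimension. By
the open mapping theorem it is closed, and $d$ is open onto it. Hence the kernel
of the last map in \eqref{seq3} is the dual of $B(M^\vee)$. The pairing is
compatible with \eqref{seq2} and \eqref{seq3}, and (1) follows.

For (2), note that $\HH^3(U,\Omega^{\le1})=H^2(U,\Omega^1)/dH^2(U,\CO)$.
Represent $e$ by a continuous functional on $\Gamma^2:=\Gamma^2(\C)$. It kills
the closed 2-forms defined on all of $U$. Since $H^0(U,\Omega^1)$ is dense in
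$\Gamma^1$, it kills $d\Gamma^1$. The space of closed modulo exact holomorphic
2-forms is the kernel of $H^2(L,\C)\to T'(\C)$, so it does not depend on the
radius. Thus our functional kills all closed germs. It therefore factors through
a continuous functional on $d\Gamma^2$, and this extends to $\Gamma^3$. In other
words, it lies in $dH^2(U,\CO)$.
\end{proof}

\section{The Kodaira-Spencer map}\label{KS}

\subsection{}\label{family}
Take the semiuniversal deformation of $X$ over $S$, cf.\ \cite{Gra}, and extend
$\Omega$ to a generator $\Omega_S$ of its relative dualizing sheaf. Choose
polynomials $g_1,\dots,g_s$ on $\C^e$ such that the $g_i\Omega$ form a basis of
$B(\C)$. Let $\CX\to\tS=S\times\C^s$ be the pull back of the family, with the
volume form
\[
\big(1+y_1g_1+\dots+y_sg_s\big)\,\Omega_S .
\]
We denote by $(R,\gm)$ the local ring of $\tS$ and put $R_k:=R/\gm^k$. From now
on, $M$ is an $R$-module of finite length.

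\begin{lemma}\label{versal}
Let $A'\to A$ be a surjection of Artin rings, and consider a deformation of
$(X,\Omega)$ over $A'$. Assume that its restriction to $A$ is identified with the
deformation induced by a map $R\to A$. Then the map and the identification
lift to $A'$.
\end{lemma}

\begin{proof}
We may assume that the kernel $J$ is killed by the maximal ideal. The versality
of $S$ provides such lifts for the underlying spaces. (The obstruction to lifting
the identification lies in $T^1\otimes J$, for the germ as well as for its Stein
representative.) Lift the values of the $y_i$ arbitrarily. Then the two volume
forms differ by an element $\sum_ic_ig_i\Omega+d\iota_\xi\Omega$ of
$H^0(U,\Omega^3)\otimes J$. The first summand is removed by changing the values
of the $y_i$, and the second by the automorphism $1+\xi$.
\end{proof}

\subsection{}\label{defK}
A derivation $v\in\Der(R,M)$ gives a map $R\to R_k\oplus M$ for large $k$. The
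induced deformation defines the Kodaira-Spencer map
\[
\kappa:\Der(R,M)\to T(M).
\]
Let $\Theta(M)$ be the module of derivations $\CO_\CX\to\CO_\CX\otimes_RM$ that
lift some $v\in\Der(R,M)$ and preserve the volume form. Its image in $\Der(R,M)$
is $\ker\kappa$.

\begin{defX}
The module $K\subseteq\Der(\hat R)$ of {\em trivial vector fields} is the image
of $\varprojlim\Theta(R_k)$.
\end{defX}

\begin{lemma}\label{kappa}
The map $\kappa$ is surjective, and it is bijective for $M=\C$. Its kernel is the
image of $K\otimes M$.
\end{lemma}

\begin{proof}
Surjectivity follows from Lemma~\ref{versal}. For $M=\C$ both sides have
dimension $\tau+s$. An element of $\Theta(M)$ is the same as a map
$R\to R_k\oplus M$ over $R_k$, together with an identification of the induced
deformation with the trivial extension. So, again by Lemma~\ref{versal}, the
additive functor $\Theta$ preserves surjections. Apply this to the maps
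$R_{k+1}\to R_k$ and to a surjection $R_k^{\,l}\to M$.
\end{proof}

\subsection{}\label{forms}
For $x\in U$ let $N_x\subseteq\C^e$ be the affine subspace through $x$ that is
orthogonal to $T_xU$. Near $x$, the intersection of $\CX$ with $N_x\times\tS$ is
the graph of a section $t\mapsto\gamma_t(x)$. It is holomorphic in $t$ and real
analytic in $x$. Pulling back functions along $\gamma$ gives compatible smooth
trivializations over all $R_k$. Moreover, for small $t$, the map $\gamma_t$
identifies a neighborhood of $L$ with an open subset of the smooth locus $U_t$ of
the fiber $X_t$.

Let $\varphi$ be the pull back of the volume form along $\gamma$. It is a closed
3-form whose coefficients depend holomorphically on $t\in\tS$. We write
$v(\varphi)$ for the result of applying a derivation $v$ to these coefficients.
With the appropriate sign convention for $\kappa$, we have
\begin{equation}\label{ksform}
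v(\varphi)\in F^2_M\qquad\mbox{and}\qquad\kappa(v)=[v(\varphi)] .
\end{equation}
Indeed, in unimodular coordinates we get $v(\varphi)=dc$ with
\[
c=v(z_1)\,dz_2\wedge dz_3+v(z_2)\,dz_3\wedge dz_1+v(z_3)\,dz_1\wedge dz_2
\in F^2_M .
\]
If $\tilde v$ is the local lift of $v$ killing the coordinates, then
$c=\iota_{v-\tilde v}\varphi$. So the differences of the forms $c$ give the
Kodaira-Spencer cocycle. The same computation applies to tangent vectors at any
small $t\in\tS$, on a neighborhood of $\gamma_t(L)$.

\subsection{}\label{embed}
Now restrict $\varphi$ to $L$. By \eqref{ksform}, the differential of
$p=[\varphi]$ at the origin is the map $T(\C)\to H$ of \eqref{seq1}. Its kernel is
$W$. Choose a morphism $w:\tS\to W$ whose differential is the identity on $W$.
Then $(w,p)$ is a closed embedding of $\tS$ into $V$. Let $(P,\gn)$ be the local
ring of $V$ and $R=P/I$ with $I=(f_1,\dots,f_l)$.

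We call a derivation {\em vertical} if it kills the coordinates of $H$, and we
write $d_Wf$ for the vertical differential of $f$. Since $W\subseteq T_0\tS$,
\begin{equation}\label{dW}
d_Wf(0)=0\qquad\mbox{for all }f\in I .
\end{equation}

Using a partition of unity on $L$, extend $\varphi$ to a family $\varphi'$ of
3-forms depending holomorphically on a point of $V$. Fix a metric on $L$, and let
$G$ be the composition of Green's operator with $d^*$. Then $dG\psi=\psi$ for exact
$\psi$. At the point $(w,m)\in V$ we take the sum of $dG\varphi'$ and the
harmonic representative of $m$. This is a family of closed forms of class $m$
extending $\varphi$. We denote it by $\varphi$, too.

\section{The Poisson bracket}\label{bracket}

\subsection{}
If $v$ is vertical, then $v(\varphi)$ is exact on $L$. For vertical $v,u$ we put
\[
\sigma(v,u):=\int_LGv(\varphi)\wedge u(\varphi).
\]
By Stokes' theorem this is skew, and $Gv(\varphi)$ may be replaced by any other
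primitive of $v(\varphi)$. On each fiber of $V\to H$, the form $\sigma$ is the pull
back of a constant 2-form on an affine space of closed 3-forms. Hence it is
closed.

\begin{lemma}\label{key}
Let $\eta\in T'(M)$, and choose $v\in\Der(R,M)$ with $\kappa(v)=\partial\eta$.
Then $v$ is vertical, and
\[
\sigma(v,u)=\langle\eta,\kappa(u)\rangle\qquad
\mbox{for all vertical }u\in\Der(R,M^\vee).
\]
Consequently, $\sigma$ is non-degenerate.
\end{lemma}

\begin{proof}
Represent $\eta$ by a 2-form $\beta$. By \eqref{ksform}, we can add an element of
$F^2_M$ to $\beta$ to achieve $d\beta=v(\varphi)$. Then $v$ is vertical, and both
sides equal $\int_L\beta\wedge u(\varphi)$.

For $M=\C$, every linear form on $W\subseteq T(\C)$ equals some
$\langle\eta,\cdot\rangle$ by Lemma~\ref{duality}. So it equals some
$\sigma(v,\cdot)$ with $v\in W$.
\end{proof}

This proves part (1) of Theorem~A. The Hamiltonian field $\nabla f$ of $f\in P$ is
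the vertical vector field with $\sigma(\nabla f,\cdot)=d_Wf$, and
$\{f,g\}:=(\nabla f)(g)$.

\begin{remark}
If $X_t$ is smooth, then Stokes' theorem and $F^4=0$ show that, on vertical
vectors in $T_t\tS$, the form $\sigma$ is induced by the intersection form of $X_t$,
up to sign. This is the connection with \cite{VG}.
\end{remark}

\begin{theorem}\label{invol}
The module $K$ is generated by the restrictions of
$\nabla f_1,\dots,\nabla f_l$ to $\tS$. In particular, $\{I,I\}\subseteq I$.
\end{theorem}

\begin{proof}
Let $\hat W:=W\otimes\hat R$ be the free module of vertical vector fields of $V$
along $\tS$, and let $N\subseteq\hat W$ be generated by the $\nabla f_a$. By
\eqref{ksform}, trivial vector fields are vertical, i.e.\ $K\subseteq\hat W$.

We identify $\Hom(\hat W,M)$ with the dual space of $\hat W\otimes M^\vee$. The
vertical elements of $\Der(R,M^\vee)$ form the common kernel of the $d_Wf_a$ on
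$\hat W\otimes M^\vee$. Therefore:
\begin{equation}\label{ann}
\begin{array}{l}
\mbox{a map $\hat W\to M$ kills all vertical elements of $\Der(R,M^\vee)$}\\
\mbox{if and only if it equals $\sum_ac_a\,d_Wf_a$ with $c_a\in M$.}
\end{array}
\end{equation}

{\it Step 1: $K\subseteq N$.} Let $v\in K$. We apply Lemma~\ref{key} with $M=R_k$
and $\eta=0$. Together with \eqref{ann} it gives $v\in N+\gm^k\hat W$. This holds
for all $k$, so $v\in N$.

{\it Step 2: $N\subseteq K$.} Put $M:=\hat W/(K+\gm^k\hat W)$, and let
$h:\hat W\to M$ be the projection. As a linear form on $\hat W\otimes M^\vee$ it
kills the image of $K\otimes M^\vee$, which is $\ker\kappa$ by Lemma~\ref{kappa}.
By Lemma~\ref{duality} there is an $\eta\in T'(M)$ with
$h(u)=\langle\eta,\kappa(u)\rangle$ for all vertical $u\in\Der(R,M^\vee)$. Choose
$v\in\Der(R,M)$ as in Lemma~\ref{key}. Then \eqref{ann} yields
\[
h':=\sigma(v,\cdot)=h+\sum_ac_a\,d_Wf_a\qquad\mbox{in }\Hom(\hat W,M).
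\]
Since $v$ is a derivation of $R$, we have $h'(\nabla f_a)=-v(f_a)=0$. So $h'$
kills $N$. By Step 1 it kills $K$, and it induces an endomorphism of $M$. By
\eqref{dW}, this endomorphism is the identity modulo $\gm$, hence bijective. Thus
the image of $N$ in $M$ is zero. This holds for all $k$, so $N\subseteq K$.

Finally, the elements of $K$ are derivations of $\hat R$. For the $\nabla f_a$
this means $\{I,I\}\subseteq I$.
\end{proof}

\begin{corollary}\label{product}
The following conditions are equivalent:
\\[0.5ex]
{\rm(i)} Every volume preserving vector field on $X$ extends to a relative volume
preserving vector field on every infinitesimal deformation of $(X,\Omega)$.
\\[0.5ex]
{\rm(ii)} $\tS=W\times S'$ for a closed subgerm $S'\subseteq H$.
\\[0.5ex]
For $b=0$, the second condition says that $S$ is smooth.
\end{corollary}

\begin{proof}
Condition (ii) says that $I$ is stable under the vertical derivatives. By
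Theorem~\ref{invol} this means $K=0$. Note that $\Theta(\C)$ is the space of volume
preserving vector fields on $X$, since $\kappa$ is injective for $M=\C$.

If $K=0$, then $\Theta(R_k)$ consists of relative vector fields. It surjects onto
$\Theta(\C)$, which gives (i). Conversely, assume (i) and take an exact sequence
$0\to M'\to M\to\C\to0$. Then each element of $\Theta(M)$ is the sum of a relative
vector field and an element of $\Theta(M')$. By induction, $\Theta(M)$ consists of
relative vector fields, so $K=0$. The last claim follows from $W=T_0\tS$ for $b=0$.
\end{proof}

\section{The obstruction map}\label{obst}

\subsection{}\label{mu}
The projection $TL\otimes\C\to T^{1,0}U|_L$ is surjective; we fix a splitting. It
turns a holomorphic vector field $\xi$ into a complex vector field on $L$, again
called $\xi$, with $\iota_\xi(\Omega|_L)=(\iota_\xi\Omega)|_L$. This gives a meaning
to
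\[
\mu_\xi=\frac12\int_L\iota_\xi\varphi\wedge\varphi\;\in P .
\]
Over $\tS$, the form $\varphi$ is locally a product of three 1-forms. Hence
$\iota_\xi\varphi\wedge\varphi=0$ there, i.e.\ $\mu_\xi\in I$.

\begin{theorem}\label{equations}
The ideal $I$ is generated by the $\mu_\xi$ with $\xi$ volume preserving.
\end{theorem}

\begin{proof}
Otherwise there is a non-zero linear form $\ell:I\to\C$ that vanishes on $\gn I$ and
on all $\mu_\xi$. By the Artin-Rees lemma we can choose $k\ge2$ with
$I\cap\gn^k\subseteq\gn I$. Put
\[
A':=P/(\ker\ell+\gn^k)\qquad\mbox{and}\qquad A:=R_k .
\]
The kernel of $A'\to A$ is a line $\C\eps$, and $f\in I$ has the image $\ell(f)\eps$
in $A'$. We will extend our deformation to $A'$ and derive a contradiction.

{\it Step 1: The obstruction class.} Over $A$, the form $\varphi$ is defined on all
of $U$. Over $A'$, it is defined on $L$. Since $U$ retracts onto $L$, there is a
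closed 3-form $\psi$ on $U$ with coefficients in $A'$ that restricts to both.

Cover $U$ by small open sets with unimodular coordinates of $U_A$. Lift them to
functions $z^a_1,z^a_2,z^a_3\in\CA^0\otimes A'$, and put
$\psi_a:=dz^a_1\wedge dz^a_2\wedge dz^a_3$. Then
\[
\psi=\psi_a+\eps\,e_a
\]
with closed 3-forms $e_a$. Locally on an overlap, the $z_i^{a'}$ are holomorphic
functions of the $z_i^a$ with coefficients in $A'$, up to $\eps$ times smooth
functions. Their Jacobian determinant is $1$ modulo $\eps$. Hence
$e_a-e_{a'}\in F^2$, and the $e_a$ define a class $e\in\HH^3(U,\Omega^{\le1})$.

{\it Step 2: The class vanishes.} On $L$ we have $\iota_\xi\psi_a\wedge\psi_a=0$.
Moreover, contracting the identity $e_a\wedge\Omega=0$ of 6-forms on $L$ gives
$\iota_\xi e_a\wedge\Omega=\iota_\xi\Omega\wedge e_a$. Thus
\[
\textstyle\frac12\,\iota_\xi\psi\wedge\psi=\eps\,\iota_\xi\Omega\wedge e_a .
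\]
Integration yields $\int_L\iota_\xi\Omega\wedge e=\ell(\mu_\xi)=0$. By
Lemma~\ref{duality}(2), we obtain $e=0$.

{\it Step 3: The extension.} Choose a 2-form $\beta$ on $U$ with
$e_a-d\beta\in F^2$ for all $a$, and put $\psi':=\psi-\eps\,d\beta$. Locally, the closed
form $e_a-d\beta$ is the differential of a $(2,0)$-form
$c_1\,dz_2\wedge dz_3+c_2\,dz_3\wedge dz_1+c_3\,dz_1\wedge dz_2$. With
$z'_i:=z^a_i+\eps c_i$ we get
\[
\psi'=dz'_1\wedge dz'_2\wedge dz'_3 .
\]
By the Dolbeault lemma, the sheaf $\{g\in\CA^0\otimes A'\,|\;dg\wedge\psi'=0\}$
consists locally of the holomorphic functions of $z'$ with coefficients in $A'$.
So it is a deformation of $U$ over $A'$ extending $U_A$, and $\psi'$ is a volume form
on it. By (\ref{setup}) this is a deformation of $(X,\Omega)$. Its periods
$[\psi']=[\psi]$ are the images in $A'$ of the coordinates $m_j$ of $H$.

{\it Step 4: The contradiction.} By Lemma~\ref{versal}, this deformation is induced
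by a map $\theta:R\to A'$ lifting $R\to A$. Comparing periods gives
$\theta(m_j)=m_j$. For the coordinates of $W$ we have $\theta(w_i)=w_i+\lambda_i\eps$
with $\lambda_i\in\C$. For $f\in I$, formula \eqref{dW} now shows
\[
0=f(w+\lambda\eps,\,m)=f(w,m)=\ell(f)\,\eps\qquad\mbox{in }A'.
\]
Hence $\ell=0$, contrary to our assumption.
\end{proof}

This completes the proof of Theorem~A.

\section{Unobstructed directions}\label{unobs}

Recall that $H^1(U,\Omega^1)$ is the dual space of $T^1=H^1(U,\Omega^2)$. This section
is devoted to the following statement.

\begin{proposition}\label{Lambda}
There is a subspace $\Lambda\subseteq T^1$ that is contained in the tangent space of
$S_{\rm red}$ and satisfies $d(\Lambda^\bot)\subseteq\Lambda$.
\end{proposition}

\subsection{}
We will construct $\Lambda$ as an $\CO_X$-submodule of $H^1(U,\Omega^2)$. Then the
claim does not depend on the choice of $\Omega$. By \cite{Ar}, we may assume in this
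section that $X$ is an affine variety with $0$ as its only singular point, and that
$\Omega$ is algebraic. The groups $H^1(U,\Omega^p)$ do not change.

Running the minimal model program on a resolution \cite{KM} gives a projective
morphism $\pi:Y\to X$ that is an isomorphism over $U$, with $Y$ terminal and
$\Q$-factorial and $K_Y$ nef over $X$. Put $E:=\pi^{-1}(0)$. By the negativity lemma,
$\operatorname{div}\Omega=-D$ with $D$ effective.

Let $\CY\to Y$ be the Deligne-Mumford stack whose charts are the local index one
covers. It has isolated hypersurface singularities. So its cotangent complex is the
reflexive sheaf $\Omega^1_\CY$, with direct image the sheaf $\Omega^{[1]}_Y$ of
reflexive 1-forms. Multiplication by $\Omega$ identifies the ideal $J$ of $D$ on $\CY$
with $\omega_\CY$. Duality for the finite covers gives
\[
\Ext^i(\Omega^1_\CY,J)=\Ext^i(\Omega^{[1]}_Y,\omega_Y).
\]
For $i=1,2$, duality for $\pi$ and local duality show that this space is dual to
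$H^{3-i}_E(Y,\Omega_Y^{[1]})$, via the Yoneda product into $H^3_E(Y,\omega_Y)$.
In the same way,
\begin{equation}\label{van}
H^2_E(\CY,\CO)=0\qquad\mbox{and}\qquad H^2_E(\CY,J)=0 .
\end{equation}
Indeed, the duals are $R^1\pi_*\omega_Y$ and $R^1\pi_*\CO_Y$. The first vanishes by
the Grauert-Riemenschneider theorem, and the second because $X$ has depth three.

\begin{defX}
$\Lambda$ is the image of $\Ext^1(\Omega_Y^{[1]},\omega_Y)\to H^1(U,\Omega^2)$.
\end{defX}

\begin{lemma}\label{divisors}
$H^1_E(Y,\Omega^{[1]}_Y)$ is spanned by the classes of Cartier divisors supported
on $E$.
\end{lemma}

\begin{proof}
Let $\nu:\tilde Y\to Y$ be a resolution, isomorphic over $U$, such that
$\tilde E:=\nu^{-1}(E)$ is a simple normal crossing divisor. Holomorphic 1-forms
extend to the resolution of an isolated threefold singularity \cite{SS}. So
$\nu_*\Omega^1_{\tilde Y}=\Omega^{[1]}_Y$, and our group embeds into
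$H^1_{\tilde E}(\Omega^1_{\tilde Y})$.

Steenbrink's theorem \cite{St} gives
$H^2(\tilde Y,\Omega^2(\log\tilde E)(-\tilde E))=0$. Dually,
$H^1_{\tilde E}(\Omega^1(\log\tilde E))=0$. By the residue sequence,
$H^1_{\tilde E}(\Omega^1_{\tilde Y})$ is spanned by the classes of the components of
$\tilde E$.

Take a combination of these classes that comes from $Y$. Since $Y$ is
$\Q$-factorial, we may subtract classes of Cartier divisors on $Y$ until it involves
only $\nu$-exceptional divisors. Its image in $R^1\nu_*\Omega^1_{\tilde Y}$ is zero,
so it has degree zero on all curves contracted by $\nu$. By the negativity lemma,
applied to the real and the imaginary part, it vanishes.
\end{proof}

\subsection{}
We show that $\Lambda$ is tangent to $S_{\rm red}$. Consider the functor of
deformations $\CY_A$ of $\CY$ together with an embedding $D\times\Spec A\to\CY_A$
extending the inclusion. Its tangent space is $\Ext^1(\Omega^1_\CY,J)$. Restriction
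to $U$ maps it to the deformation functor of $X$, and the image of the tangent map is
$\Lambda$. So it suffices to prove that this functor is smooth.

Take such a deformation $\CY_n$ over $\C[t]/(t^{n+1})$. Denote by $\Omega_n$ its
sheaf of relative differentials and by $J_n$ the ideal of the trivial deformation of
$D$. Both are flat over the base. By the $T^1$-lifting theorem \cite{FM}, the functor
is smooth if all the maps
\[
\Ext^1(\Omega_n,J_n)\to\Ext^1(\Omega_n,J_{n-1})
\]
are surjective. By the sequence $0\to J\to J_n\to J_{n-1}\to0$, we have to show the
following: an element $o\in\Ext^2(\Omega_n,J)=\Ext^2(\Omega^1_\CY,J)$ that vanishes in
$\Ext^2(\Omega_n,J_n)$ is zero.

Let $c\in H^1_E(\Omega^1_\CY)$ be the class of a Cartier divisor supported on $E$. It
is the logarithmic derivative of an element of $H^1_E(\CO^*_\CY)$. By \eqref{van},
this element lifts to $H^1_E(\CO^*_{\CY_n})$, so $c$ lifts to $H^1_E(\Omega_n)$.
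Therefore the product $o\cdot c\in H^3_E(J)$ vanishes in $H^3_E(J_n)$. Again by
\eqref{van}, we have $H^2_E(J_{n-1})=0$, and so $o\cdot c=0$. Lemma~\ref{divisors} and
duality give $o=0$.

\subsection{}
It remains to consider an element $\eta\in\Lambda^\bot\subseteq H^1(U,\Omega^1)$. Its
image in $H^2_E(Y,\Omega^{[1]}_Y)$ pairs trivially with
$\Ext^1(\Omega^{[1]}_Y,\omega_Y)$, so it is zero. Hence $\eta$ extends to
$H^1(Y,\Omega^{[1]}_Y)$. Then $d\eta$ extends to
\[
H^1(Y,\Omega^{[2]}_Y)=H^1\big(Y,\mathcal Hom(\Omega^{[1]}_Y,\omega_Y)\big)
\subseteq\Ext^1(\Omega^{[1]}_Y,\omega_Y).
\]
Thus $d\eta\in\Lambda$, which proves Proposition~\ref{Lambda}.

\section{The components}\label{comp}

\subsection{}\label{general}
We choose representatives of $\tS\subseteq V$ on which $\varphi$ is defined, $\sigma$ is
non-degenerate, and $\{I,I\}\subseteq I$. We may assume that all fibers $X_t$ are
Gorenstein, with finitely many singular points $x_i$ lying inside $\gamma_t(L)$. By
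openness of versality \cite{Bi}, we may also assume that each germ $(\tS,t)$ is smooth
over the product of the base spaces of the $(X_t,x_i)$.

Let $Z=Z_0\times\C^s$ be an irreducible component of $\tS$, taken with its reduced
structure and with an irreducible representative. The next lemma compares a change of
the volume form on a general fiber with a tangent vector of $Z$.

\begin{lemma}\label{volume}
There is a dense Zariski open subset $Z^\circ\subseteq Z$ with the following property.
For $t\in Z^\circ$ and $g\in\CO(X_t)$ there are a vector $v\in T_tZ$ and a 2-form $\beta$
on $L$ such that
\[
v(\varphi)-g\varphi_t=d\beta\qquad\mbox{and}\qquad
\int_L\beta\wedge u(\varphi)=0\;\mbox{ for all vertical }u\in T_t\tS .
\]
\end{lemma}

\begin{proof}
Let the $q_j$ generate the ideal of $Z$ in $V$. It suffices to solve, at $t$, the
following linear system for a vector $v\in W\times H$ and scalars $c_a$:
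\begin{gather*}
v(q_j)=0,\qquad[v(\varphi)]=[g\varphi]\;\mbox{ in }H,\\
\int_LG\big(v(\varphi)-g\varphi\big)\wedge u(\varphi)=\sum_ac_a\,u(f_a)\quad
\mbox{for all }u\in W.
\end{gather*}
Its coefficient matrix is holomorphic on $Z$ and does not involve $g$. Let $Z^\circ$ be
the locus where this matrix has maximal rank.

First let $g$ be a polynomial on $\C^e$. By Lemma~\ref{kappa}, there are derivations
$v\in\Der(R,R_k)$ with $\kappa(v)=[g\varphi]$. They form finite-dimensional affine
spaces, so we can choose them compatibly and obtain $v\in\Der(\hat R)$. Like every
derivation in characteristic zero, $v$ preserves the minimal primes. Modulo $\gm^k$ we
have $v(\varphi)-g\varphi=dc$ with $c\in F^2$. This gives the second equation. Since
$F^4=0$, statement \eqref{ann} gives the third one modulo each $\gm^k$, hence over
$\hat R$.

So the system is solvable over $\hat\CO_{Z,0}$. Thus the augmented matrix has the same
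generic rank on $Z$ as the coefficient matrix, and the system is solvable at all
$t\in Z^\circ$. For fixed $t$, solvability is a closed condition on $g$, and the
polynomials are dense in $\CO(X_t)$.
\end{proof}

We shrink $Z^\circ$ so that it is smooth and meets no other component.

\begin{theorem}\label{coiso}
The ideal of $Z$ is closed under the Poisson bracket. Moreover,
$\dim Z_0\ge\rho/2$ and $\rho\ge\tau-s-b$.
\end{theorem}

\begin{proof}
Fix $t\in Z^\circ$. Since $X_t$ is Stein, the groups $H^1(U_t,\Omega^p)$ are the direct
sums of the corresponding groups of the germs $(X_t,x_i)$. By Stokes' theorem, the
pairing of $H^1(U_t,\Omega^1)$ with $H^1(U_t,\Omega^2)$ given by integration over
$\gamma_t(L)$ is the sum of the local pairings. Let
\[
T_{\rm red}\subseteq H^1(U_t,\Omega^2)=\textstyle\bigoplus_iT^1_{X_t,x_i}
\]
be the sum of the tangent spaces of the reduced base spaces. By (\ref{general}), the
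Kodaira-Spencer map $T_t\tS\to H^1(U_t,\Omega^2)$, $u\mapsto\bar u$, is surjective, and
$T_tZ$ is the preimage of $T_{\rm red}$.

{\it Step 1: $Z$ is coisotropic.} Let $u$ be a vertical vector at $t$ that is
$\sigma$-orthogonal to all vertical vectors in $T_tZ$. We have to show $u\in T_tZ$.

The $\nabla f_a$ are vector fields on $\tS$, so they are tangent to $Z$. Hence
$u(f_a)=\sigma(\nabla f_a,u)=0$, i.e.\ $u\in T_t\tS$. It remains to check
$\langle\eta,\bar u\rangle=0$ for every $\eta\in T_{\rm red}^\bot\subseteq H^1(U_t,\Omega^1)$.

Proposition~\ref{Lambda}, applied to the points $x_i$, gives $d\eta\in T_{\rm red}$.
Choose $v_1\in T_tZ$ with $\bar v_1=d\eta$. By \eqref{seq2} for $U_t$, the classes
$\partial\eta$ and $\kappa(v_1)$ in $\HH^3(U_t,\Omega^{\ge2})$ differ by the class of a
holomorphic 3-form. So, near $\gamma_t(L)$, we can represent $\eta$ by a 2-form $\beta_1$
with
\[
d\beta_1=v_1(\varphi)+g\varphi_t\qquad\mbox{for some }g\in\CO(X_t).
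\]
Let $v_2$ and $\beta_2$ be associated to $g$ by Lemma~\ref{volume}. Then
$v:=v_1+v_2\in T_tZ$ satisfies $v(\varphi)=d(\beta_1+\beta_2)$. Thus $v$ is vertical, and
\[
0=\sigma(v,u)=\int_L(\beta_1+\beta_2)\wedge u(\varphi)
=\int_L\beta_1\wedge u(\varphi)=\langle\eta,\bar u\rangle .
\]
This proves $u\in T_tZ$. It applies to $u=\nabla f$ for every $f$ vanishing on $Z$, which
gives the first claim.

{\it Step 2: The dimension.} Embed $S$ into $T^1$, and extend the projection
$\tS\to S$ to a map $q:V\to T^1$. On the dual space $H^1(U,\Omega^1)$ of $T^1$ we obtain
the skew forms
\[
\Pi_t(\eta,\eta'):=\{\eta\circ q,\,\eta'\circ q\}(t).
\]
By Lemma~\ref{key}, the value of $\nabla(\eta\circ q)$ at the origin is $\partial\eta$.
Hence $\Pi_0(\eta,\eta')=\langle\eta',d\eta\rangle$ has rank $\rho$, and $\Pi_t$ has rank
at least $\rho$ for small $t$. By Step 1, the conormal space of $Z_0$ at $q(t)$ is
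isotropic for $\Pi_t$. So its dimension $\tau-\dim Z_0$ is at most $\tau-\rho/2$.

Finally, the form $\langle\eta',\partial\eta\rangle$ on $T'(\C)$ has rank
$\dim W\ge\tau+s-b$. The form $\Pi_0$ is its restriction to a subspace of codimension
$s$. Thus $\rho\ge\dim W-2s\ge\tau-s-b$.
\end{proof}

This is Theorem~B, except for its last statement, which follows from
Proposition~\ref{graded} below.

\subsection{}\label{periods}
Now we prove Theorem~C. A Gorenstein singularity is canonical if and only if it is
rational, and this is an open condition in flat families \cite{El}. So we may assume that
all $X_t$ are canonical. Let $H_t\subseteq H$ be the image of $H^3(X_t,\C)$ under
$\gamma_t^*$. It is a rational subspace, and we claim that
\begin{equation}\label{Ht}
H_t=\{\,[g\varphi_t]\;|\;g\in\CO(X_t)\}.
\end{equation}

A class on $X_t$ extends to a neighborhood in $\C^e$, which can be chosen to be Stein
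\cite{Si}. There it is represented by a closed holomorphic 3-form. This gives one
inclusion.

Conversely, since $X_t$ is canonical, a holomorphic 3-form on $U_t$ extends to a
resolution $\tilde X_t$ with simple normal crossing exceptional divisor $E$. The complex
of forms on $E$ modulo torsion resolves $\C_E$, cf.\ \cite{Fr}, and it is zero in degree
three. So the class of our form vanishes on $E$. It therefore comes from
$H^3(\tilde X_t,E)=H^3(X_t)$, and \eqref{Ht} follows.

By \eqref{Ht} and Lemma~\ref{volume}, we have
\[
p(t)\in H_t\subseteq dp\,(T_tZ)\qquad\mbox{for all }t\in Z^\circ .
\]
There are only countably many rational subspaces. By Baire's theorem, one of them, say
$H_Z$, equals $H_t$ on a non-meager subset of $Z^\circ$. Then $p(Z)\subseteq H_Z$, and
$dp\,(T_tZ)=H_Z$ on this subset. In particular, $H_Z$ is the linear span of $p(Z)$. So it
is unique, and $H_t=H_Z$ outside a meager set.

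Finally, \eqref{Ht} for $t=0$ shows that $p(0)=0$ and $B(\C)\subseteq W$. If $W=0$, then
$s=0$ and $p$ is a closed embedding of $S=\tS$. It identifies each component $Z$ with the
germ of $H_Z$. This proves Theorem~C.

\section{Examples}

We begin by computing the invariants of a quasihomogeneous singularity. Let $X$ carry a
good $\C^*$-action, and let $\Omega$ be homogeneous of degree $a$.

\begin{proposition}\label{graded}
We have $\rho=\tau-\dim T^1(-a)$ and $\dim T^1(-a)\le b$. If $X$ is canonical, then
$s=0$, $\;\dim T^1(-a)=b$, and $\dim W=\rho=\tau-b$.
\end{proposition}

\begin{proof}
$T^1(-a)$ corresponds to the invariant part of $H^1(U,\Omega^2)$. The complex
$H^1(U,\Omega^\bullet)$ has non-zero terms only in degrees one and two. By Cartan's
formula for the Euler field, $d$ is bijective in all non-zero weights.

The quotient $\Sigma$ of the punctured cone by $\C^*$ is a projective surface with
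quotient singularities. Its reflexive forms satisfy the usual Hodge theory. Since
$H^1(\Sigma,\CO)=0$, we have $b_1(\Sigma)=b_3(\Sigma)=0$ and $b=b_2(\Sigma)-1$. The
invariant $p$-forms on the cone are an extension of $\Omega^{[p-1]}_\Sigma$ by
$\Omega^{[p]}_\Sigma$, and the connecting maps are given by an ample class. So the
invariant part of $H^1(U,\Omega^2)$ has dimension $h^{1,1}(\Sigma)-1\le b$. The invariant
part of $H^1(U,\Omega^1)$ comes from $H^{1,1}(\Sigma)$, and $d$ vanishes on it. This
proves the first two claims.

If $X$ is canonical, then all holomorphic 3-forms have positive weights. Hence they are
exact, and $h^{2,0}(\Sigma)=0$. So $s=0$ and $b=h^{1,1}(\Sigma)-1$. Moreover, $\partial$
coincides with $d$, and $W$ is its image.
\end{proof}

\subsection{}
Let $X$ be the toric singularity associated to a lattice polygon $Q$ with primitive edges,
and let $R^*$ be the degree of its volume form. By \cite{Al}, the space $T^1$ is
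concentrated in degree $-R^*$. Hence $W=0$, and the period map identifies $T^1$ with $H$.
Theorem~C recovers the linearity of the components. It shows in addition that the subspace
belonging to a maximal Minkowski decomposition of $Q$ is the image of $H^3(X_t,\C)$.

Theorem~A explains the shape of the equations. All our choices can be made equivariantly
for the compact torus. Then the coordinates of $H$ have degree $R^*$, and $\mu_\xi$ has
degree $\deg\xi+2R^*$. So $\mu_\xi=0$ unless $\deg\xi$ is a multiple of $R^*$. The volume
preserving vector fields of these degrees are
\[
\xi=\chi^{(k-2)R^*}\,\partial_n\qquad\mbox{with }k\ge2\mbox{ and }\langle n,R^*\rangle=0,
\]
where $\partial_n$ runs through the Lie algebra of the torus. Thus $I$ is generated by at
most two forms in each degree $k\ge2$. This is the pattern of the vector valued power
sums $\sum_it_i^kd^i$ of \cite{Al,AK}.

For the hexagon, $X$ is the cone over the del Pezzo surface of degree six. Here
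$\tau=b=3$, and $S$ is the union of a plane and a line. The line shows once more that a
component can have dimension less than $\tau/2$ if $b\neq0$.

\subsection{}
The Hamiltonian fields in Theorem~A can be non-zero even if $S$ is smooth. Let $X$ be the
cone over a smooth quartic surface $\Sigma$. Then $a=0$, $\tau=81$, $s=1$, and $b=21$. The
invariant part of $T(\C)$ is the 20-dimensional space $F^1H^2_{\rm prim}(\Sigma)$, and it
injects into $H$. So $\dim W=62$, and $\tS$ is a smooth hypersurface in the
83-dimensional germ $V$.

The Euler field $\xi$ preserves $\Omega$, and $\iota_\xi\Omega$ is the pull back of the
holomorphic 2-form of $\Sigma$. The differential of $\mu_\xi$ at the origin is the cup
product with the non-zero class $[\iota_\xi\Omega]\in H^2(L,\C)$. Hence $\mu_\xi$ is the
equation of $\tS$. By Theorem~\ref{invol}, the module $K$ is generated by $\nabla\mu_\xi$.
It contains the generator of the $\C^*$-action on $\tS$, so $\nabla\mu_\xi\neq0$.

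\end{document}
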